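\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\e}{{\mathrm e}}
\renewcommand{\Pr}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\Ex}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\dom}{dom}

\title{Online Coloring Is Polylogarithmic in the Random-Order Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider online coloring of general graphs whose vertices arrive in uniformly random order. If an adversary chooses the order, every algorithm has competitive ratio $\Omega(n/\log^2 n)$ on graphs with $n$ vertices, even with randomization and unlimited computation. Our main result is a deterministic $O(\log^2 n)$-competitive algorithm for random order. We also show that no randomized algorithm achieves $o(\log^2 n/(\log\log n)^2)$. Hence the optimal competitive ratio is $(\log n)^{2-o(1)}$.

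The algorithm is in the spirit of the primal approach to online packing LPs of Kesselheim, Radke, T\"onnis and V\"ocking. For each vertex it solves an offline problem on previously seen vertices together with the new one, and it acts on the share that the new vertex receives. It needs to know neither $n$ nor the chromatic number. It is not a polynomial-time algorithm, which the hardness of offline coloring rules out. The only property of graphs that we use is that subsets of independent sets are independent. We therefore obtain the same guarantee for hypergraph coloring and for vector bin packing in any dimension.
\end{abstract}

\section{Introduction}

In many allocation problems no request may be turned down. The requests have to be divided into groups that can share a resource, such as a frequency, a time slot or a server, and the cost is the number of groups. The basic model for making these decisions under uncertainty is online graph coloring. The vertices of an unknown graph appear one by one, each with its edges to earlier vertices, and each must at once receive a color that none of its earlier neighbors has.

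In the worst case this problem is nearly hopeless. Giving every vertex its own color is $n$-competitive, and Halld\'orsson and Szegedy~\cite{HS94} showed that every online algorithm has competitive ratio $\Omega(n/\log^2 n)$. Their bound is caused by a lack of information and holds regardless of running time. It carries over to problems that contain coloring, most notably to vector bin packing~\cite{ACKS13}.

It is natural to ask how much of this hardness remains in the random-order model, where the graph is still arbitrary but its vertices arrive according to a uniformly random permutation. The usual way to exploit random order is to learn a few parameters, such as prices, from the first requests. For coloring it is unclear what these parameters should be. An optimal coloring of the first half of the vertices may not extend to a single further vertex. Moreover, it does not suffice to treat most vertices well, since a small set of neglected vertices can cost far more colors than the optimum.

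In this paper, we determine the competitive ratio of online coloring in the random-order model up to a factor of $O((\log\log n)^2)$. It is $O(\log^2 n)$ and $\Omega(\log^2 n/(\log\log n)^2)$. So almost all of the worst-case hardness is due to the arrival order, but a logarithmic ratio is out of reach.

\subsection{Model and Definitions}
\label{sec:model}

An instance consists of a set $V$ of $n$ requests and a family $\I \subseteq 2^V$ of \emph{independent sets}. The family contains all singletons and is \emph{downward closed}, that is, every subset of a member is a member. In graph coloring, the requests are the vertices and $\I$ consists of the sets that contain no edge. A coloring of $S \subseteq V$ is \emph{proper} if every color class is independent. We write $\chi(S)$ for the least number of colors in a proper coloring of $S$, and $\chi = \chi(V)$.

The requests arrive in a uniformly random order $v_1, \ldots, v_n$. In step $t$ the algorithm learns which subsets of $\{v_1, \ldots, v_t\}$ are independent, and it has to color $v_t$ irrevocably so that the coloring remains proper. We denote the total number of colors by $\ALG$. An algorithm is \emph{$\rho$-competitive} if $\Ex{\ALG} \le \rho\chi$ on every instance. As in the worst-case lower bounds, there is no restriction on the running time.

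We abbreviate $S \cup \{v\}$ by $S+v$. A \emph{$k$-precoloring} is a proper coloring $J$ of some set $\dom J \subseteq V$ with colors from $[k]$, and its size is $|J| = |\dom J|$. For $v \notin \dom J$, we write $J+(v,c)$ for the assignment that additionally gives color $c$ to $v$. We define
\[
\G_k(J) = \{ T \subseteq V \mid J \text{ extends to a proper coloring of } \dom J \cup T \text{ with colors from } [k] \} \enspace.
\]
This family is non-empty and downward closed. For an assignment that is not proper, the same definition gives the empty family.

\subsection{Our Results}

Our main contribution is a deterministic algorithm that uses $O(\chi \log n \log(2n/\chi))$ colors in expectation on every instance (Theorem~\ref{thm:upper}). In particular, it is $O(\log^2 n)$-competitive.

Our use of an offline solution on revealed requests is in the spirit of the technique of Kesselheim et al.~\cite{KRTV14} for packing LPs. They solve the offline problem on the revealed requests and give the current request its share of the solution. As this request is a uniformly random member of the revealed set, its share is as good as the average share. We work with a \emph{palette} of about $\chi$ colors, some of which have already been given to requests. Our offline problem asks which of the revealed requests could still be added to the palette. We take its solution of maximum entropy, and we admit the current request if its share is large. This keeps the entropy high, so that a palette with $f$ requests would reject only $O(f \log n)$ of the requests in the sample it is based on.

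The main difficulty is that the contents of a palette depend on the sample, and that the requests rejected by one palette do not reach the next one in random order. We resolve it by proving a version of the symmetry between sample and current request that has an exponentially small failure probability. It then holds for all possible contents of a palette at once. As a result, $O(\log n)$ palettes suffice while the number of arrivals doubles.

Our second contribution shows that both logarithms are needed, apart from $\log\log n$ factors. Already on graphs, every randomized algorithm has competitive ratio $\Omega(\log^2 n/(\log\log n)^2)$ (Theorem~\ref{thm:lower}). We do not close the remaining gap. The graphs in this bound have chromatic number $n^{\Omega(1)}$, and we do not claim that our algorithm is close to optimal for constant $\chi$.

Finally, we show that both bounds hold for vector bin packing with unrestricted dimension, and that the upper bound improves to $O(\log n)$ for i.i.d.\ requests if $n$ samples are available in advance.

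Our algorithm takes exponential time. Since it is NP-hard to approximate the chromatic number within $n^{1-\epsilon}$~\cite{Z07}, no polynomial-time algorithm has a comparable guarantee unless $\mathrm{NP} \subseteq \mathrm{BPP}$.

\subsection{Related Work}

For adversarial order, the first sublinear competitive ratio was $O(n/\log^* n)$, due to Lov\'asz et al.~\cite{LST89}. With randomization, Vishwanathan~\cite{V92} obtained $O(n/\sqrt{\log n})$ and Halld\'orsson~\cite{H97} obtained $O(n/\log n)$, which is close to the lower bound of~\cite{HS94}. Vishwanathan also colored $3$-colorable graphs with $\tilde{O}(\sqrt{n})$ colors and showed that $k$-colorable graphs require $\Omega(\log^{k-1} n)$ colors for fixed $k$. For $2$-colorable hypergraphs a linear number of colors is necessary~\cite{NI08}. Azar et al.~\cite{ACKS13} proved a lower bound of $\Omega(d^{1-\epsilon})$ for $d$-dimensional vector bin packing.

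In the random-order model, Bosek et al.~\cite{BGLP24} showed that First-Fit uses $\Theta(\log n/\log\log n)$ colors on the worst forests. The work closest to ours is a recent paper by Yoneda and Yoneda~\cite{YY26}. They study whether random arrivals allow better algorithms for $k$-colorable graphs, for example $O(n^{1/2-\epsilon})$ colors for $k=3$. Only an excerpt of that paper was available to us, so we cannot compare the bounds, and we make no claim of priority for fixed $k$. Our subject is the competitive ratio when the chromatic number is unrestricted. For this ratio we are aware of neither an earlier polylogarithmic upper bound nor an earlier superlogarithmic lower bound.

Re-solving the offline problem in every step was used by Kesselheim et al.\ for weighted matching~\cite{KRTV13} and for packing LPs~\cite{KRTV14}. These are maximization problems, in which a request that does not fit can be discarded. The same is true for selecting a single independent set, which G\"obel et al.~\cite{GHKSV14} studied in graphs of bounded inductive independence. For an arbitrary downward-closed family that is known in advance, Rubinstein~\cite{R16} gave polylogarithmic prophet and secretary algorithms. The idea of keeping the probability of a good extension large, at a cost of $O(\log n)$ in the exponent per accepted element, appears in his work. Gupta et al.~\cite{GKL21} used counting and entropy potentials for set cover in random order.

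We borrow three further ideas. Our use of two independent solutions in Lemma~\ref{lem:transfer} is in the spirit of Talagrand's control by several points~\cite{T95}. The factor $1/j!$ in Lemma~\ref{lem:phase} plays the same role as the probability that a path arrives in increasing order in analyses of random greedy algorithms~\cite{NO08,BGLP24}. Our lower bound hides a few large groups among many small ones, as Babaioff et al.~\cite{BIK07} did for the secretary problem with downward-closed constraints.

\section{A Counting Algorithm for Online Coloring}
\label{sec:algo}

The algorithm works in phases of doubling length. At the beginning of a phase, the requests seen so far form the \emph{sample} $A$, and we set $k = \chi(A)+1$. The phase uses a sequence of palettes, each consisting of $k$ new colors. The contents of a palette are a $k$-precoloring $J$. We measure how much room it leaves by
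\[
Z(J) = |\{ T \subseteq A \mid T \in \G_k(J) \}| \enspace,
\]
the number of subsets of the sample that could still be added to it. The colors that the requests in $A$ received in earlier phases play no role here.

When $v$ arrives, its \emph{share} of color $c$ is $Z(J+(v,c))/Z(J)$. This is the fraction of these subsets that can be added together with $v$ when $v$ has color $c$. The palette \emph{rejects} $v$ if all $k$ shares are less than $\frac{1}{2k}$. We put $v$ into the first palette that does not reject it.

\begin{algorithm}
\caption{Online coloring\label{alg:coloring}}
Give $v_1$ a color of its own\;
\For(\tcp*[f]{phase $a$}){$a = 1, 2, 4, 8, \ldots$}{
  Set $A := \{v_1, \ldots, v_a\}$ and $k := \chi(A)+1$\;
  Let $J_1, J_2, \ldots$ be empty $k$-precolorings\;
  \For(\tcp*[f]{steps $a+1$ to $2a$}){\emph{each of the next $a$ requests} $v$}{
    Let $(j,c)$ be the lexicographically first pair with $c \in [k]$ and $Z(J_j+(v,c)) \ge \frac{1}{2k} Z(J_j)$\;
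    Set $J_j := J_j + (v,c)$\;
    Give $v$ the color $(a,j,c)$\;
  }
}
\end{algorithm}

An empty palette never rejects a request, because $A$ can be colored with the first $k-1$ colors, so that the share of color $k$ is $1$. Hence the pair $(j,c)$ exists. The coloring remains proper because $Z(J_j)$ remains positive. Finally, an empty palette has $Z = 2^{|A|}$, and each admitted request reduces $Z$ by a factor of at most $2k$.

\begin{observation}
\label{obs:room}
At all times, every palette satisfies $Z(J_j) \ge 2^{|A|} (2k)^{-|J_j|}$.
\end{observation}

The analysis has two parts. In Section~\ref{sec:one} we show that the number of future requests that a palette would reject is at most $O(\log n)$ times the number of requests it contains. In Section~\ref{sec:many} we deduce that few palettes are ever used.

\subsection{A Single Palette}
\label{sec:one}

We first consider a fixed set $U$ of $m$ requests and a fixed non-empty downward-closed family $\G \subseteq 2^U$. For $A \subseteq U$, let $\G[A] = \G \cap 2^A$ and let $T$ be uniformly distributed on $\G[A]$. We define
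\[
\Phi(A) = \ln \frac{2^{|A|}}{|\G[A]|} \qquad \text{and} \qquad \beta_v(A) = \Pr{T+v \notin \G} \quad \text{for } v \in U \enspace.
\]
We bound the values $\beta_v(A)$ first inside $A$ (Lemma~\ref{lem:inside}), then outside of a random $A$ (Lemma~\ref{lem:transfer}), and finally for all the families $\G_k(J)$ simultaneously (Lemma~\ref{lem:uniform}).

\begin{lemma}
\label{lem:inside}
For every $A \subseteq U$ we have $\sum_{v \in A} \beta_v(A)^2 \le 2\Phi(A)$.
\end{lemma}

\begin{proof}
Let $v \in A$ and write $\beta_v = \beta_v(A)$. As $\G$ is downward closed, deleting $v$ is a bijection from the sets in $\G[A]$ that contain $v$ to the sets $T' \in \G[A]$ with $v \notin T'$ and $T'+v \in \G$. All remaining sets $T' \in \G[A]$ have $T'+v \notin \G$. Therefore $\Pr{v \in T} = (1-\beta_v)/2$. An indicator with this mean has entropy at most $\ln 2 - \beta_v^2/2$, where we use natural logarithms. By subadditivity of entropy,
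\[
|A| \ln 2 - \Phi(A) = \ln |\G[A]| \le \sum_{v \in A} \left( \ln 2 - \frac{\beta_v^2}{2} \right) \enspace. \qedhere
\]
\end{proof}

For a fixed family we could now argue as in~\cite{KRTV14}. If $\beta_v(A) > \frac12$, then $\beta_v(A+v) = \frac{\beta_v(A)}{2-\beta_v(A)} > \frac13$. By Lemma~\ref{lem:inside}, at most $18\Phi(A+v)$ members of $A+v$ have such a large value, and the current request is a uniformly random member. However, the family $\G_k(J)$ of a palette is not fixed, as $J$ was chosen with the help of $A$. We therefore need a version of this symmetry that is strong enough for a union bound over $J$.

\begin{lemma}
\label{lem:transfer}
Let $A$ be a uniformly random subset of $U$ of size $a$, where $m/3 \le a < m$, and let $x > 0$. With probability at least $1-(m+1)\e^{-x}$,
\[
\left| \left\{ v \in U \setminus A \;\middle|\; \beta_v(A) > \tfrac12 \right\} \right| \le 56 \left( 4\Phi(A) + x \right) \enspace.
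\]
\end{lemma}

\begin{proof}
For arbitrary sets $T_1, T_2 \subseteq U$, let
\[
D = D(T_1,T_2) = \{ v \in U \setminus (T_1 \cup T_2) \mid T_1+v \notin \G \text{ and } T_2+v \notin \G \} \enspace.
\]
This set is defined without reference to $A$. We will bound the quantity
\[
W(A) = 4^{-|A|} \sum_{T_1, T_2 \subseteq A} \exp\left( \frac{|D \setminus A|}{14} - |D \cap A| \right)
\]
from above and from below.

For the upper bound, let $A'$ contain each request of $U$ independently with probability $p = a/m$, and let $T_1$ and $T_2$ be independent uniformly random subsets of $A'$. Conditioned on $T_1$ and $T_2$, the set $D$ is fixed, and each of its elements belongs to $A'$ independently with probability
\[
\frac{p/4}{p/4 + 1 - p} \ge \frac19 \enspace.
\]
Since $\frac89 \e^{1/14} + \frac19 \e^{-1} < 1$, the conditional expectation of $\exp(|D \setminus A'|/14 - |D \cap A'|)$ is at most $1$. Hence $\Ex{W(A')} \le 1$. The most likely size of $A'$ is $a$, so $\Pr{|A'| = a} \ge \frac{1}{m+1}$, and conditioned on this size $A'$ is distributed like $A$. We get $\Ex{W(A)} \le m+1$. By Markov's inequality, $\ln W(A) \le x$ with probability at least $1-(m+1)\e^{-x}$.

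For the lower bound, fix $A$ and keep only the terms with $T_1, T_2 \in \G[A]$. They form an $\e^{-2\Phi(A)}$ fraction of all terms. For such a pair, the conditions $T_1+v \notin \G$ and $T_2+v \notin \G$ already imply $v \notin T_1 \cup T_2$. So for a uniformly random such pair, each $v \in U$ lies in $D$ with probability exactly $\beta_v(A)^2$. Jensen's inequality and Lemma~\ref{lem:inside} give
\[
\ln W(A) \ge -2\Phi(A) + \frac{1}{14} \sum_{v \in U \setminus A} \beta_v(A)^2 - \sum_{v \in A} \beta_v(A)^2
\ge \frac{1}{14} \sum_{v \in U \setminus A} \beta_v(A)^2 - 4\Phi(A) \enspace.
\]
If $\ln W(A) \le x$, the last sum is at most $14(4\Phi(A)+x)$. Each request with $\beta_v(A) > \frac12$ contributes more than $\frac14$ to it.
\end{proof}

Now let $L = 840 \ln m$. We call a sample $A \subseteq U$ \emph{good} if the following holds for all $k \in [m]$ and all non-empty $k$-precolorings $J$ with $\dom J \subseteq U \setminus A$ and $Z(J) \ge 2^{|A|}(2k)^{-|J|}$: a palette with contents $J$ would reject at most $L|J|$ of the requests in $U \setminus (A \cup \dom J)$.

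\begin{lemma}
\label{lem:uniform}
A uniformly random subset $A \subseteq U$ of size $a$, where $m/3 \le a < m$, is good with probability at least $1 - 1/m$.
\end{lemma}

\begin{proof}
Note that $m \ge 2$. For $f \ge 1$ there are at most $m \cdot (m^2)^f \le m^{3f}$ pairs $(k,J)$ of a number $k \in [m]$ and a $k$-precoloring of size $f$ with domain in $U$. For each of them, we apply Lemma~\ref{lem:transfer} to $\G = \G_k(J) \cap 2^U$ with $x = 7f \ln m$. The probability that any of these bounds fails is at most
\[
\sum_{f \ge 1} m^{3f} (m+1) m^{-7f} = \frac{m+1}{m^4-1} \le \frac1m \enspace.
\]

Suppose that none fails, and let $k$ and $J$ be as in the definition of a good sample. For the corresponding family we have $|\G[A]| = Z(J)$, and so $\Phi(A) \le |J| \ln(2k) \le 2|J| \ln m$. Consider a request $v \in U \setminus (A \cup \dom J)$ that would be rejected. If $T+v \in \G_k(J)$, then $T \in \G_k(J+(v,c))$ for some color $c$. Hence
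\[
1 - \beta_v(A) \le \sum_{c \in [k]} \frac{Z(J+(v,c))}{Z(J)} < \frac12 \enspace.
\]
The number of these requests is therefore at most $56 (8+7) |J| \ln m = L|J|$.
\end{proof}

\subsection{Many Palettes}
\label{sec:many}

A request enters palette $j+1$ only if palette $j$ rejects it. For a good sample, palette $j+1$ therefore grows at a rate that is at most proportional to the current size of palette $j$. This bound counts all requests that palette $j$ would reject, whether or not they would get that far. For this reason we need no information about the order in which requests reach a palette.

\begin{lemma}
\label{lem:phase}
Let a set $U$ of $m$ requests arrive in uniformly random order, and let $A$ consist of the first $a$ of them, where $m/3 \le a < m$. Suppose that a phase with sample $A$ is run in steps $a+1, \ldots, t^*$ for a fixed $t^* \le m$, and let $H = \sum_{t=a+1}^{t^*} \frac{1}{m-t+1}$. Then the expected number of colors used in these steps is
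\[
O\big( (1+H) \log m \big) \cdot \Ex{\chi(A)} \enspace.
\]
\end{lemma}

\begin{proof}
At most $m$ colors are used in any case. By Lemma~\ref{lem:uniform}, the samples that are not good contribute at most $1$ to the expectation. From now on we condition on a good set $A$. This fixes $k = \chi(A)+1 \le m$, and the order of $U \setminus A$ is still uniformly random.

Let $N_j(t)$ be the size of $J_j$ after step $t$, and let $h_t = \frac{1}{m-t+1}$. Given the first $t-1$ arrivals, $v_t$ is uniform among the remaining $m-t+1$ requests. Palette $j$ would reject at most $L N_j(t-1)$ of them. For a non-empty palette this follows from Observation~\ref{obs:room} because $A$ is good, and an empty palette rejects nothing. Summing over the steps, we get
\[
\Ex{N_{j+1}(t)} \le L \sum_{\tau = a+1}^{t} h_\tau \, \Ex{N_j(\tau-1)} \qquad \text{for } j \ge 1 \text{ and } a \le t \le t^* \enspace.
\]
Starting from $N_1(t) \le m$, induction on $j$ yields
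\[
\Ex{N_{j+1}(t)} \le m L^j \sum_{a < \tau_1 < \cdots < \tau_j \le t} h_{\tau_1} \cdots h_{\tau_j} \le m \frac{(LH)^j}{j!} \enspace.
\]
Set $j_0 = \lceil 2\e LH + \log_2 m \rceil$. For $j \ge j_0$ we have $(LH)^j/j! \le (\e LH/j)^j \le 2^{-j}$. Hence the expected number of non-empty palettes is at most
\[
j_0 + \sum_{j \ge j_0} \Ex{N_{j+1}(t^*)} \le j_0 + \sum_{j \ge j_0} m 2^{-j} \le j_0 + 2 = O\big( (1+H) \log m \big) \enspace.
\]
Each palette has $\chi(A)+1 \le 2\chi(A)$ colors.
\end{proof}

It remains to add up the phases. The set $U$ appears only in the analysis, so we are free to choose it.

\begin{theorem}
\label{thm:upper}
On every instance, Algorithm~\ref{alg:coloring} uses $O(\chi \log n \log(2n/\chi))$ colors in expectation. In particular, it is $O(\log^2 n)$-competitive.
\end{theorem}

\begin{proof}
The first step and the phases with $a < \chi$ comprise fewer than $2\chi$ requests. Together with the last $\chi$ requests of the input, they account for at most $3\chi$ colors. We disregard all of these steps.

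There remain at most $1 + \log_2(n/\chi)$ phases, namely those with $\chi \le a < n$. For such a phase, let $m = \min\{3a, n\}$ and condition on the set $U$ of the first $m$ requests. Their order is uniformly random, so Lemma~\ref{lem:phase} applies with $t^* = \min\{2a, n-\chi\}$, and $\chi(A) \le \chi$.

If $3a \le n$, then $H \le \frac{a}{a+1} < 1$, and the phase uses $O(\chi \log n)$ colors in expectation. At most two phases have $3a > n$. For these, $H \le \sum_{r = \chi+1}^{n} \frac1r \le \ln(n/\chi)$, so each of them uses $O(\chi \log n \log(2n/\chi))$ colors in expectation. Summing over the phases proves the claim.
\end{proof}

\section{A Lower Bound for Graphs}
\label{sec:lower}

The lower bound combines two effects, each of which costs a factor of order $s \approx \log n/\log\log n$. We use a gadget on which an online algorithm needs $\Omega(s)$ times more colors than necessary. We then arrange many gadgets in $s$ levels that tend to arrive one after the other, in such a way that colors can hardly be shared between levels.

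Let $s$ be a sufficiently large integer. Asymptotic notation refers to $s \to \infty$. Set
\[
N = s^{12s} \enspace, \qquad R = s^{3s} = N^{1/4} \enspace, \qquad b = s^4 \enspace, \qquad q = \frac{1}{2s^2} \enspace.
\]
Consider the complete $b$-ary tree whose nodes have depths $0, \ldots, s-1$. Every node has $N$ \emph{base vertices} and its own set of $RN/s$ \emph{labels}, which is divided into $N/s$ \emph{batches} of $R$ labels. We make the following random choices independently.
\begin{enumerate}
\item[(i)] Every base vertex receives each label of its node with probability $1/N$. Two base vertices of the same node are adjacent if and only if they have no common label.
\item[(ii)] If one node is a proper ancestor of another, then each base vertex of the first is adjacent to each base vertex of the second with probability $q$.
\end{enumerate}
There are no other edges between base vertices. To obtain the graph $G$, we replace every base vertex at depth $i$ by $2^i$ pairwise non-adjacent \emph{copies}. Copies of different base vertices are adjacent if and only if the base vertices are. The number of vertices of $G$ is at most $N(2b)^s \le s^{17s}$.

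\subsection{The Offline Optimum}

A typical label is held by about one base vertex. There are so many labels, however, that in hindsight one can always find a label held by $s$ suitable base vertices.

\begin{lemma}
\label{lem:offline}
With probability $1-o(1)$, the chromatic number of $G$ is at most $3N/s$.
\end{lemma}

\begin{proof}
It suffices to color the base vertices. We process the nodes from the root downwards and use each of the colors $1, \ldots, 3N/s$ at most $s$ times per node. When we reach a node $w$, we have not yet looked at its labels or at the edges between $w$ and its ancestors. Call a color $c$ \emph{free} at a base vertex $v$ of $w$ if $v$ has no neighbor of color $c$ in a proper ancestor of $w$. These events are independent for different pairs $(v,c)$, since they concern disjoint sets of potential edges. Each has probability at least $1 - qs^2 = \frac12$.

For $c = 1, \ldots, N/s$, we perform the following step as long as more than $N/s$ base vertices of $w$ are uncolored. The step only inspects where $c$ is free and who holds the labels of batch $c$, which is independent of the previous steps. By a Chernoff bound, except with probability $\exp(-N/(16s))$, we can fix $r = \lceil N/(4s) \rceil$ uncolored base vertices at which $c$ is free. A given label of batch $c$ is held by exactly $s$ of them with probability
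\[
\binom{r}{s} N^{-s} \left(1 - \frac1N\right)^{r-s} \ge \frac12 \left( \frac{r}{sN} \right)^s \ge \frac12 (4s^2)^{-s} \enspace.
\]
So one of the $R$ labels of the batch has this property, except with probability $\exp(-\frac12 (s/4)^s)$. Its $s$ holders are pairwise non-adjacent, and we give them color $c$.

Afterwards at most $N/s$ base vertices of $w$ are uncolored. One by one, we give them distinct free colors among the remaining $2N/s$ colors. Each of them has at least $N/s$ unused colors to choose from, so such a step fails with probability at most $2^{-N/s}$.

Every successful step colors a base vertex. Hence there are at most $s^{17s}$ steps in total, and the probability that one of them fails is $o(1)$.
\end{proof}

\subsection{The Online Cost}

Fix an online algorithm and its random bits. We generate the random order by giving each vertex of $G$ an independent exponentially distributed arrival time with mean $1$. The arrival time and the color of a base vertex are those of its first copy. When a base vertex arrives, we may tell the algorithm its identity, its labels, and its edges to earlier base vertices. This determines everything that the algorithm sees. Observe that the labels and the edges of type (ii) revealed at this moment are independent of the arrival times and of all previous decisions.

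A base vertex at depth $i$ is \emph{punctual} if it arrives in the interval $[2^{-i}, 2^{1-i})$. Its arrival time is exponentially distributed with mean $2^{-i}$, so this happens with probability $\e^{-1} - \e^{-2} > \frac15$. The punctual base vertices of a node arrive after those of all its proper descendants. Let $C_w$ be the set of colors of the punctual base vertices of node $w$.

\begin{lemma}
\label{lem:node}
For every node $w$ we have $\Ex{|C_w|} \ge N/200$.
\end{lemma}

\begin{proof}
Call a set of base vertices of $w$ \emph{regular} if each of them has at most $R$ labels and any two have at most three common labels. The expected number of labels of a base vertex is $R/s$, so it has more than $R$ labels with probability at most $2^{-R}$. Two given base vertices have four common labels with probability at most $(RN \cdot N^{-2})^4 = N^{-3}$. Hence, with probability $1-o(1)$, the set of all base vertices of $w$ is regular and at least $N/5$ of them are punctual. Call this event $\mathcal{F}$.

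We say that a punctual base vertex $v$ of $w$ is \emph{lucky} if the earlier punctual base vertices of $w$ form a regular set, they have fewer than $N/100$ different colors, and $v$ receives a color that at least two of them have. Condition on a history before the arrival of $v$ that satisfies the first two requirements. Consider a color that two of these earlier base vertices have, say $u$ and $u'$. To receive it, $v$ needs a common label of $u$ and $u'$, or else two different labels, one of $u$ and one of $u'$. This has probability at most $3/N + (R/N)^2 \le 4/N$. By a union bound over the colors, $v$ is lucky with probability at most $\frac{1}{25}$. So the number $X$ of lucky base vertices satisfies $\Ex{X} \le N/25$.

If $\mathcal{F}$ occurs and $|C_w| < N/100$, then all punctual base vertices except the first two of each color are lucky. In this case $X \ge N/5 - N/50 = 9N/50$. By Markov's inequality, $\Pr{|C_w| < N/100} \le \frac29 + o(1) \le \frac12$.
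\end{proof}

The next lemma shows that a color which is used at a node is rare below this node.

\begin{lemma}
\label{lem:levels}
With probability $1-o(1)$, the following holds for every node $w$ and every color $\gamma \in C_w$: fewer than $b$ proper descendants $w'$ of $w$ have $\gamma \in C_{w'}$.
\end{lemma}

\begin{proof}
When a punctual base vertex $v$ of $w$ arrives, the sets $C_{w'}$ of all proper descendants are already determined. If $\gamma$ lies in at least $b$ of them, then $v$ can receive $\gamma$ only if $b$ specific edges of type (ii) are absent. This has probability $(1-q)^b \le \e^{-s^2/2}$. A union bound over the colors in use and over the base vertices bounds the failure probability by $s^{34s} \e^{-s^2/2} = o(1)$.
\end{proof}

We now combine the lemmas by giving all levels of the tree the same total weight.

\begin{theorem}
\label{thm:lower}
Every randomized online algorithm for coloring graphs with $n$ vertices in random order has competitive ratio $\Omega(\log^2 n/(\log\log n)^2)$, even if it knows $n$.
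\end{theorem}

\begin{proof}
Give each node $w$ at depth $i$ the weight $\mu(w) = b^{-i}$, which is the probability that $w$ lies on a uniformly random path from the root to a leaf. Let $Y = \sum_w \mu(w) |C_w|$. The total weight is $s$, so $Y \le sN$. Lemma~\ref{lem:node} gives $\Ex{Y} \ge sN/200$.

Let $\mathcal{E}$ be the event that the conclusions of Lemmas~\ref{lem:offline} and~\ref{lem:levels} both hold. Suppose that $\mathcal{E}$ occurs, fix a color $\gamma$, and consider the nodes $w$ with $\gamma \in C_w$. Those that have no proper ancestor of this kind have total weight at most $1$, because a path from the root meets at most one of them. Below such a node $w$ there are fewer than $b$ further nodes that use $\gamma$, each of weight at most $\mu(w)/b$. Therefore $\gamma$ contributes at most $2$ to $Y$, and so $\ALG \ge Y/2$. Averaging over the graph, the order and the random bits of the algorithm, we get
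\[
\Ex{\ALG \cdot \mathbf{1}_{\mathcal{E}}} \ge \frac12 \left( \frac{sN}{200} - o(1) \cdot sN \right) \ge \frac{sN}{500} \enspace.
\]
Consequently, some outcome of $G$ has chromatic number at most $3N/s$ and forces $\Ex{\ALG} \ge sN/500$. The ratio on this graph is at least $s^2/1500$.

Given a large $n$, we choose the largest $s$ with $s^{17s} \le n$ and add isolated vertices until there are $n$ vertices. They affect none of the arguments above, and $s = \Theta(\log n/\log\log n)$.
\end{proof}

\section{Extensions and Variants}

\subsection{Hypergraph Coloring and Vector Bin Packing}

In hypergraph coloring, a set is independent if it contains no hyperedge, and a hyperedge is revealed with its last vertex. This is an instance of our model and it contains graph coloring, so Theorems~\ref{thm:upper} and~\ref{thm:lower} apply directly.

In vector bin packing, the requests are vectors in $[0,1]^d$, and a set fits into one bin if its sum is at most $1$ in every coordinate. For the lower bound we have to make sure that a vector does not give away edges to future vertices.

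\begin{theorem}
Vector bin packing with $n$ vectors in random order has an $O(\log^2 n)$-competitive algorithm, with a constant that does not depend on $d$. For $d = n^2$, every algorithm has competitive ratio $\Omega(\log^2 n/(\log\log n)^2)$.
\end{theorem}

\begin{proof}
The sets that fit into a bin form a downward-closed family, so the first claim follows from Theorem~\ref{thm:upper}.

For the second claim, we represent a graph on $n$ vertices by vectors in $\{0,1\}^d$ with $n$ ones each. Every edge has its own coordinate, in which exactly its two endpoints have a one. The remaining ones of a vector are in coordinates that no other vector uses. A set of vectors fits into a bin if and only if the vertices are independent. Any two representations differ by a permutation of the coordinates.

A representation can be generated online. A new vertex takes a uniformly random coordinate that is not yet shared from each of its earlier neighbors, and it fills up with uniformly random unused coordinates. This procedure is invariant under permutations of the coordinates. Hence it produces a uniformly random representation for every arrival order, which means that the representation is independent of the order. A $\rho$-competitive packing algorithm thus yields a $\rho$-competitive coloring algorithm, and Theorem~\ref{thm:lower} applies.
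\end{proof}

\subsection{An Improved Bound with Samples}

One logarithm in Theorem~\ref{thm:upper} counts the phases, which are needed only because the algorithm starts without a sample. Suppose instead that the $n$ requests are independent draws from an unknown distribution over types, and that independence of a set depends only on its multiset of types. Suppose also that the algorithm is given $n$ additional draws in advance. It can test independence of sets containing these samples, but it does not have to color them.

\begin{theorem}
In this setting, a single phase of Algorithm~\ref{alg:coloring}, with the samples as the set $A$, uses $O(\log n) \cdot \Ex{\chi}$ colors in expectation.
\end{theorem}

\begin{proof}
List the samples, then the requests, and then $n$ further draws that exist only in the analysis. Permuting these $3n$ draws uniformly at random does not change their joint distribution. We may therefore condition on the draws and apply Lemma~\ref{lem:phase} with $m = 3n$, $a = n$ and $t^* = 2n$. Here $H < 1$, so the expected number of colors is $O(\log n) \cdot \Ex{\chi(A)}$. The samples and the requests have the same distribution, which gives $\Ex{\chi(A)} = \Ex{\chi}$.
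\end{proof}

\end{document}
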